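# Smooth compactly supported stationary and rotating solutions of the SQG equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct nonradial stationary solutions of the inviscid SQG equation that are $C^\infty$ and compactly supported. They can be nonnegative and can have any symmetry order $m\ge2$. Near a radially decreasing vortex, and with bounded supports, they exist in $C^\gamma$ for $\gamma<1$ and do not exist for $\gamma>1$. If the supports may grow, they approach the vortex in every Sobolev norm. We also show that a dense set of radially decreasing vortices carries branches of $C_c^\infty$ rotating solutions for all $m\ge 2$ at once. The proofs cover the generalized SQG equations and use no computer assistance.

## 1. Introduction

For $0<\alpha<2$ consider
$$\partial_t\theta+u\cdot\nabla\theta=0,\qquad u=-\nabla^\perp G\theta,\qquad G\theta(x)=\frac1{2\pi}\int_{\mathbb R^2}\frac{\theta(y)}{|x-y|^\alpha}\,dy, \tag{1}$$
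where $\nabla^\perp=(-\partial_2,\partial_1)$. The SQG equation is the case $\alpha=1$. A compactly supported function $\Theta$ is an *$\Omega$-state* if
$$\nabla^\perp\big(G\Theta+\tfrac\Omega2|x|^2\big)\cdot\nabla\Theta=0. \tag{2}$$
Rotating a smooth $\Omega$-state with angular velocity $\Omega$ gives a global smooth solution of (1) with finite energy. For $\Omega=0$ this solution is stationary.

### Previous results

Castro, Córdoba and Gómez-Serrano [3] found the first nontrivial global classical solutions of SQG with finite energy. These are 3-fold rotating states of finite regularity. They bifurcate from one explicit $C^4$ profile, which decreases from $1$ to $0$ on $[0.95,1]$. The proof is computer-assisted.

Smooth travelling and co-rotating solutions made of separated vortices were later built in [1, 2, 14]. Castro, Faraco, Mengual and Solera [4] obtained global smooth solutions that are not rigid motions.

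Nonradial stationary *patches*, which are discontinuous, were found by Gómez-Serrano [12]; see also [7, 15]. The existence of smooth nonradial stationary SQG solutions with finite energy was open until Castro, Fernández and García [5] settled it in 2026. Their solutions satisfy $\theta=(G\theta)^3$, change sign and have a large symmetry order. They are not compactly supported.

Gómez-Serrano, Park, Shi and Yao [13] proved that nonnegative smooth compactly supported states with $\Omega\le0$ are radial if their superlevel sets are simply connected. For the Euler equation they proved this with no topological assumption. For Euler, compactly supported stationary flows that are not locally radial were constructed in class $C^k$ in [10] and in class $C^\infty$ in [9].

### New results

A *profile* is a nonzero radial function in $C_c^\infty(\mathbb R^2)$. It is *monotone* if it is nonincreasing in $r=|x|$. For radial $\theta\in C_c^\infty$, define smooth radial functions $q,\omega$ by
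$$\nabla\theta=-q\,x,\qquad \nabla G\theta=-\omega\,x,$$
and put $S=\operatorname{supp}q\subset[0,\infty)$. Thus $\omega$ is the angular velocity of the fluid.

Let $m\ge2$. An *$m$-branch issuing from a profile $\theta_*$* is a family of $\Omega_\varepsilon$-states $\Theta_\varepsilon$, $|\varepsilon|<\varepsilon_0$, with the following properties.

- $\Theta_\varepsilon(x)$ and $\Omega_\varepsilon$ are $C^\infty$ in $(\varepsilon,x)$, and $\Theta_0=\theta_*$.
- If $\theta_*$ is supported in the open disc $B_R$, then so is $\Theta_\varepsilon$ for small $\varepsilon$.
- For $\varepsilon\neq0$, the isometries preserving $\Theta_\varepsilon$ form exactly the dihedral group $D_m$ of order $2m$.

For $1<\gamma<2$ we write $C^\gamma=C^{1,\gamma-1}$.

**Theorem 1 (stationary solutions).** *Let $0<\alpha<2$, $m\ge2$, and let $\theta_0$ be any monotone profile.*

*(i) For every $0<\gamma<\alpha$ and $\delta>0$, an $m$-branch of nonnegative stationary solutions issues from a profile $\theta_*$ that has the same support as $\theta_0$ and satisfies $\|\theta_*-\theta_0\|_{C^\gamma}<\delta$. The same holds with $\Omega_\varepsilon\equiv\Omega$ for any given $\Omega<0$.*

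*(ii) For every $N$ and $\delta>0$, an $m$-branch of stationary solutions issues from a profile $\theta_*$ with $\|\theta_*-\theta_0\|_{H^N}<\delta$.*

*(iii) For every $\gamma>\max(1,\alpha)$ and $R>0$ there is $\delta>0$ such that every stationary $\Theta$ supported in $B_R$ with $\|\Theta-\theta_0\|_{C^\gamma}<\delta$ is radial about some point.*

To our knowledge, these are the first smooth compactly supported nonradial stationary solutions of SQG, and the first smooth nonnegative ones with finite energy. Part (i) shows that the Euler rigidity theorem of [13] fails in $C_c^\infty$ for every $\alpha\in(0,2)$. By (iii), the exponent $\alpha$ in (i) is the exact threshold when $\alpha\ge1$, and the supports in (ii) cannot stay bounded when $N$ is large. We do not treat the range $\alpha\le\gamma\le\max(1,\alpha)$.

**Theorem 2 (any profile, any angular velocity).** *Let $1\le\alpha<2$, $\Omega\in\mathbb R$ and $\delta>0$. Let $\theta_0$ be continuous, radial and zero for $|x|\ge1$. For all large $m$ there is an $m$-branch supported in $B_1$, with $\Omega_\varepsilon\equiv\Omega$ and $\|\Theta_\varepsilon-\theta_0\|_{L^\infty}<\delta$.*

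**Theorem 3 (rotating solutions from a given profile).** *Let $0<\alpha<2$, let $\theta_0$ be a monotone profile, and put $\omega_-=\min_S\omega$. An $m$-branch of nonnegative states with $0<\Omega_\varepsilon<\omega_-$ issues from $\theta_0$ itself in each of the following cases.*

*(i) $m\ge 2$ and $S\subset[(1-a)b,b]$ for some $b>0$, where $a=a(m,\alpha)>0$. For SQG one can take $a=1/(3m)$.*

*(ii) The minimum $\omega_-$ is attained at a point where $q>0$. Here every $m\ge2$ is allowed.*

*The profiles satisfying (ii) are dense among monotone profiles in every $H^N$ norm.*

Thus the single profile, the single symmetry order and the finite regularity of [3] are replaced by a dense set of profiles, all $m\ge2$, and $C^\infty$ solutions. For the layer $[0.95,1]$ of [3], case (i) covers every smooth monotone profile and $m=2,\dots,6$.

### Method

We seek $\Theta=f(|x|^2/2+v)$ and require the relative stream function to be a function of the same quantity near $\operatorname{supp}\nabla\Theta$. This is a smooth Fredholm problem for a merely continuous unknown $v$, and regularity follows afterwards. Its spectrum is controlled by positivity.

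Perturbing the level sets of a thin layer comes from [3]. Using different functional relations on different layers appears for Euler in [9, 10]. Comparing angular modes through principal eigenvalues of positive kernels is used in [11]. The compactness argument for rigidity is in the spirit of [16].

## 2. Radial preliminaries

In polar coordinates $(r,\varphi)$,
$$G\big(h(r)\cos k\varphi\big)=\cos k\varphi\int_0^\infty K_k(r,\rho)h(\rho)\,\rho\,d\rho,\qquad K_k(r,\rho)=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{\cos k\varphi\,d\varphi}{|r-\rho e^{i\varphi}|^{\alpha}},$$
and likewise for sines. Write $(1-z)^{-\alpha/2}=\sum\beta_nz^n$. Since $\beta_{n+1}/\beta_n=(n+\alpha/2)/(n+1)$, the $\beta_n$ are positive and strictly decreasing, and $\beta_n\asymp n^{\alpha/2-1}$. Expanding $|(1-te^{i\varphi})^{-\alpha/2}|^2$ gives
$$K_k(r,\rho)=\frac{\kappa_k(t)}{\max(r,\rho)^{\alpha}},\qquad t=\frac{\min(r,\rho)}{\max(r,\rho)},\qquad \kappa_k(t)=\sum_{n\ge0}\beta_n\beta_{n+k}t^{2n+k}. \tag{3}$$
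Hence, for distinct $r,\rho>0$,
$$K_1>K_2>\dots>0,\qquad K_k\to0\ \text{ as }k\to\infty. \tag{4}$$
Also $\kappa_k(1)\in(0,\infty]$, and $\kappa_k(1)=\infty$ if $\alpha\ge1$.

We have $\cos\varphi-\cos m\varphi=O(\varphi^2)$ and $|r-\rho e^{i\varphi}|\ge2\sqrt{r\rho}\,|\sin(\varphi/2)|$. By dominated convergence, $K_1-K_m$ extends continuously to $(0,\infty)^2$. Let $d_m$ be its value at $(1,1)$. By (3), $d_m\ge\beta_1-\beta_m>0$.

For a profile $\theta$ and $k\ge1$, put
$$d\nu=|q|\,r\,dr=|\theta'(r)|\,dr,\qquad w_k(r)=w_k[\theta](r)=\int K_k(r,\rho)\frac\rho r\,d\nu(\rho).$$
For the dilated profile $\theta(\cdot/b)$, the functions $\omega$ and $w_k$ become $b^{-\alpha}\omega(\cdot/b)$ and $b^{-\alpha}w_k(\cdot/b)$.

From $2|h(r)h(\rho)|\le h(r)^2\rho/r+h(\rho)^2r/\rho$ we get, for any two profiles $\theta,\tilde\theta$,
$$\iint K_k(r,\rho)\,|h(r)h(\rho)|\,d\nu(r)\,d\tilde\nu(\rho)\le\frac12\int w_k[\tilde\theta]\,h^2\,d\nu+\frac12\int w_k[\theta]\,h^2\,d\tilde\nu. \tag{5}$$

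**Lemma 4.** *Each $w_k$ extends continuously to $[0,\infty)$, and $w_k(0)=0$ for $k\ge2$. As $k\to\infty$, $w_k\to0$ locally uniformly. If $\theta$ is monotone, then $\omega=w_1>w_m\ge0$ on $[0,\infty)$ for every $m\ge2$.*

*Proof.* We have $rw_k(r)\cos k\varphi=G(|q|\,r\cos k\varphi)$. The argument of $G$ is Lipschitz with compact support, so this function is $C^1$. It vanishes at the origin. For $k\ge2$ its gradient also vanishes there, by $k$-fold symmetry. This proves the first assertion. The second follows from (4), dominated convergence and Dini's theorem.

If $q\ge0$, then $G(qx_1)=-\partial_1G\theta=\omega x_1$, so $\omega=w_1$. The strict inequality for $r>0$ follows from (4). At the origin, (3) gives $w_1(0)\ge\beta_1\int\rho^{-\alpha}d\nu>0$. ∎

An *$a$-plateau* is a monotone profile $g$ equal to $1$ for $r\le1-a$ and to $0$ for $r\ge1$. Its measure $\nu_g$ is a probability measure on $[1-a,1]$. Therefore, on this interval,
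$$w_k[g]\ge(1-a)\kappa_k(1-a),\qquad \omega_g-w_m[g]=d_m+o(1)\quad(a\to0), \tag{6}$$
uniformly in $r$ and $g$.

**Lemma 5.** *Let $m\ge2$, and let $U$ be continuous near $r=1$ with $U(1)>0$. There are $0<\lambda_-<\lambda_+$ and a plateau $g$ such that, on $S_g$,*
$$\lambda_-(\omega_g-w_m[g])<U<\lambda_-\omega_g,\qquad 2U<\lambda_+(\omega_g-w_m[g]). \tag{7}$$

*Proof.* Fix $0<c<\kappa_m(1)$. Put $\lambda_-=U(1)/(d_m+c)$ and $\lambda_+=3U(1)/d_m$, and take $a$ small in (6). ∎

Call a pair $(\theta,\Omega)$ *admissible* if $W=\omega-\Omega$ has no zero on $S$ and $qW\ge0$. For such a pair define
$$T_kh(r)=\frac1{|W(r)|}\int K_k(r,\rho)h(\rho)\,d\nu(\rho)\quad\text{on }L^2(|W|\,d\nu),\qquad \mu_k=\|T_k\|.$$

**Lemma 6.** *The operator $T_k$ is compact and self-adjoint. Its norm is a simple eigenvalue with a positive eigenfunction, and*
$$\mu_k=\max_{h\ne0}\frac{\iint K_k(r,\rho)h(r)h(\rho)\,d\nu\,d\nu}{\int|W|h^2\,d\nu}. \tag{8}$$
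*Moreover $\mu_1>\mu_2>\cdots$. If $w_m<|W|$ on $S$, then $\mu_m<1$.*

*Proof.* Let $V=q/W$ on $S$ and $V=0$ elsewhere. The isometry $h\mapsto\pi^{-1/2}|qW|^{1/2}h\cos k\varphi$ into $L^2(\mathbb R^2)$ intertwines $T_k$ with $V^{1/2}GV^{1/2}$. The latter is self-adjoint. It is compact because $V$ is bounded with compact support and $|x|^{-\alpha}\in L^1_{\rm loc}$.

Replacing $h$ by $|h|$ strictly increases the absolute value of the numerator in (8), unless $h$ has one sign. So the norm is an eigenvalue and each of its eigenfunctions has one sign. By the eigenvalue equation this sign is strict. Two such functions cannot be orthogonal, so the eigenvalue is simple.

Testing (8) with the positive eigenfunction of $T_{k+1}$ and using (4) gives $\mu_k>\mu_{k+1}$. The last claim follows from (5). ∎

## 3. Bifurcation in $C_c^\infty$

We use the Crandall–Rabinowitz theorem [6] in the following form. Let $\mathcal F(\tau,v)$ be a $C^\infty$ map between Banach spaces, defined near $(0,0)$, with $\tau\in\mathbb R$ and $\mathcal F(\tau,0)=0$. Suppose that $D_v\mathcal F(0,0)$ is Fredholm of index zero with kernel $\mathbb Rv_*\ne\{0\}$, and that $\partial_\tau D_v\mathcal F(0,0)v_*$ is not in its range. Then $\mathcal F$ vanishes on a $C^\infty$ curve $(\tau(\varepsilon),v_\varepsilon)$ with $\tau(0)=0$ and $v_\varepsilon=\varepsilon v_*+O(\varepsilon^2)$.

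**Proposition 7.** *Let $(\theta,\Omega)$ be admissible, with $\mu_m=1$ for some $m\ge2$, and let $h>0$ satisfy $T_mh=h$. Let $\dot\Omega\in\mathbb R$. Let $\dot\theta\in C_c^\infty$ be radial, possibly zero, with associated functions $\dot q,\dot\omega$. Put $\dot W=\dot\omega-\dot\Omega$, and assume that $|\dot q|\le C|q|$ and*
$$\int_0^\infty(q\dot W-\dot qW)\,h^2\,r\,dr\ne0. \tag{9}$$
*Then an $m$-branch issues from $\theta$, with $\Omega_\varepsilon=\Omega+\tau(\varepsilon)\dot\Omega$ and $\tau(0)=0$. If $\theta(0)>0$ and $\theta+\tau\dot\theta\ge0$ for small $|\tau|$, then $\Theta_\varepsilon\ge0$.*

*Proof.* **Step 1: the equation.** Put $s=|x|^2/2$, $\theta_\tau=\theta+\tau\dot\theta$ and $\Omega^\tau=\Omega+\tau\dot\Omega$. By Whitney's theorem on even functions [17],
$$\theta_\tau=f_\tau(s),\qquad G\theta_\tau+\Omega^\tau s=P_\tau(s),$$
with $f_\tau,P_\tau\in C^\infty(\mathbb R)$ affine in $\tau$. Here $f_\tau'(s)=-(q+\tau\dot q)$ and $P_\tau'(s)=-(W+\tau\dot W)$.

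Let
$$A=\{x:\operatorname{dist}(|x|,S)\le2\eta\},\qquad A'=\{x:\operatorname{dist}(|x|,S)\le\eta\}.$$
Choose $\eta>0$ so small that $W\ne0$ on $A$, and that $0\notin A$ if $0\notin S$. Let $X$ be the space of continuous functions on $A$ that are even and $2\pi/m$-periodic in $\varphi$, with the supremum norm. For small $v\in X$ put
$$\Theta[\tau,v]=f_\tau(s+v)\ \text{ on }A,\qquad \Theta[\tau,v]=\theta_\tau\ \text{ off }A.$$
For $x\in A\setminus A'$, the function $f_\tau$ is constant on an interval of fixed length centred at $s(x)$. Hence $\Theta[\tau,v]=\theta_\tau$ off $A'$, and $\Theta[\tau,v]$ is continuous.

The operator $Lv=Wv-G(qv)$ on $X$ is invertible plus compact, so it is Fredholm of index zero. It preserves the splitting $X=X_0\oplus X_1$ into radial functions and functions of zero angular mean.

We remove its possible radial kernel by a correction of finite rank. Let $d=\dim\ker L|_{X_0}$. Polynomials in $s$ are dense in $X_0$, so there are polynomials $e_1(s),\dots,e_d(s)$ spanning a complement of $LX_0$ in $X_0$. Choose $\ell_1,\dots,\ell_d\in X^*$ that vanish on $X_1$ and restrict to a basis of the dual of $\ker L|_{X_0}$. Then
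$$Mv=Lv-\sum_i\ell_i(v)e_i(s)$$
is injective on $X_0$, hence invertible there. It equals $L$ on $X_1$.

Define
$$\Phi_{\tau,v}=P_\tau+\sum_i\ell_i(v)e_i,\qquad \mathcal F(\tau,v)=\big(G\Theta[\tau,v]+\Omega^\tau s\big)\big|_A-\Phi_{\tau,v}(s+v).$$
Composition with a smooth function is a $C^\infty$ operation on $C(A)$. So $\mathcal F$ is a $C^\infty$ map into $X$, and
$$\mathcal F(\tau,0)=0,\qquad D_v\mathcal F(\tau,0)v=Mv+\tau\big(\dot Wv-G(\dot qv)\big).$$

**Step 2: the kernel.** Suppose $Mv=0$. Then $v\in X_1$. Each Fourier coefficient $v_k(r)$, $k=m,2m,\dots$, satisfies
$$Wv_k=\int K_k(\cdot,\rho)\,q\,v_k\,\rho\,d\rho. \tag{10}$$
By admissibility, $\operatorname{sgn}(W)v_k$ is a fixed point of $T_k$. For $k>m$ we have $\mu_k<1$, so $qv_k=0$, and then $v_k=0$ by (10). For $k=m$, the function $qv_m$ is a multiple of $|q|h$, and it determines $v_m$. So the kernel has dimension at most one.

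Conversely, put $v_*=W^{-1}G(|q|h\cos m\varphi)\in L^2(A)$. Then $qv_*=|q|h\cos m\varphi$, so $v_*=W^{-1}G(qv_*)$. Since $|x|^{-\alpha}\in L^p_{\rm loc}$ for some $p>1$, finitely many applications of Young's inequality show that $v_*$ is bounded. It is then continuous. Thus $\ker M=\mathbb Rv_*$.

**Step 3: transversality.** The functional $y\mapsto\int qv_*y\,dx$ vanishes on radial functions. It vanishes on the range of $L$, because $G$ is symmetric and $Lv_*=0$. Hence it vanishes on the range of $M$. Its value at $\dot Wv_*-G(\dot qv_*)$ is
$$\int(q\dot W-\dot qW)v_*^2\,dx=\pi\int_0^\infty(q\dot W-\dot qW)h^2r\,dr\ne0.$$
So the Crandall–Rabinowitz theorem gives a curve $(\tau(\varepsilon),v_\varepsilon)$. Write $\Theta_\varepsilon,\Phi_\varepsilon,\Omega_\varepsilon$ for the corresponding objects, and put $\Psi_\varepsilon=G\Theta_\varepsilon+\Omega_\varepsilon s$. On $A$,
$$\Theta_\varepsilon=f_{\tau(\varepsilon)}(s+v_\varepsilon),\qquad \Psi_\varepsilon=\Phi_\varepsilon(s+v_\varepsilon). \tag{11}$$

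**Step 4: regularity.** We have $\Phi_\varepsilon'(s+v_\varepsilon)=-W+O(\varepsilon)\neq0$ on $A$. By the implicit function theorem, locally in $(\varepsilon,x)$,
$$s+v_\varepsilon(x)=\Xi(\varepsilon,\Psi_\varepsilon(x)) \tag{12}$$
with $\Xi$ smooth.

Fix an irrational $\sigma\in(0,\min(1,2-\alpha))$. The kernel of $G$, smoothly cut off at infinity, has $L^1$ modulus of continuity $O(|y|^\sigma)$. So $G$ maps compactly supported $C^{n\sigma}$ functions boundedly into $C^{(n+1)\sigma}_{\rm loc}$, for $n=0,1,2,\dots$

Suppose that every $\partial_\varepsilon^j\Theta_\varepsilon$ is bounded in $C^{n\sigma}$, locally uniformly in $\varepsilon$. This holds for $n=0$. Then every $\partial_\varepsilon^j\Psi_\varepsilon$ is bounded in $C^{(n+1)\sigma}_{\rm loc}$. By (12), (11) and the chain rule, the same is true of $\partial^j_\varepsilon\Theta_\varepsilon$ in the interior of $A$. Off $A'$ we have $\Theta_\varepsilon=\theta_{\tau(\varepsilon)}$. So the hypothesis holds for $n+1$. By induction, $\Theta_\varepsilon(x)$ is $C^\infty$ in $(\varepsilon,x)$, and so is $v_\varepsilon(x)$ in the interior of $A$.

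By (11), $\nabla\Theta_\varepsilon$ and $\nabla\Psi_\varepsilon$ are parallel in the interior of $A$. Off $A'$, $\nabla\Theta_\varepsilon=0$. Thus (2) holds on $\mathbb R^2$.

**Step 5: symmetry, support and sign.** An isometry preserving $\Theta_\varepsilon$ fixes the barycentre of $|\Theta_\varepsilon|$, which is the origin. It therefore preserves the $m$-th angular Fourier component $c_\varepsilon(r)\cos m\varphi$ of $\Theta_\varepsilon$. Since
$$\Theta_\varepsilon=\theta_{\tau(\varepsilon)}-\varepsilon|q|h\cos m\varphi+O(\varepsilon^2),$$
we have $c_\varepsilon\not\equiv0$ for small $\varepsilon\ne0$. So the isometry lies in $D_m$. The assertions on support and sign follow from (11), because $\|v_\varepsilon\|_\infty\to0$. ∎

## 4. Adding one layer

We now fix $\Omega$ and use the height of an added layer as the bifurcation parameter. Objects associated with $\theta_1$ and $g$ carry the subscripts $1$ and $g$.

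**Proposition 8.** *Let $(\theta_1,\Omega)$ be admissible, $W=\omega_1-\Omega$ and $m\ge2$. Let $g$ be a monotone profile with $S_g\cap S_1=\emptyset$, and let $0<\lambda_-<\lambda_+$. Assume that (7) holds on $S_g$ with $U=W$, and that*
$$w_m[\theta_1]\le W\ \text{ on }S_g,\qquad w_m[\theta_1]+2\lambda_+\omega_g<|W|\ \text{ on }S_1. \tag{13}$$
*Then for some $\lambda\in(\lambda_-,\lambda_+)$, Proposition 7 applies to $(\theta_1-\lambda g,\Omega)$ with $\dot\theta=-g$ and $\dot\Omega=0$.*

*Proof.* For $\lambda\in[\lambda_-,\lambda_+]$, the profile $\theta^\lambda=\theta_1-\lambda g$ has
$$q^\lambda=q_1-\lambda q_g,\qquad W^\lambda=W-\lambda\omega_g,\qquad \nu^\lambda=\nu_1+\lambda\nu_g.$$
In particular $w_m[\theta^\lambda]=w_m[\theta_1]+\lambda w_m[g]$.

On $S_g$ we have $q^\lambda\le0$, and $W^\lambda<0$ by (7). On $S_1$, (13) shows that $W^\lambda$ has the sign of $W$ and that
$$|W^\lambda|>w_m[\theta_1]+\lambda\omega_g\ge w_m[\theta^\lambda]. \tag{14}$$
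So $(\theta^\lambda,\Omega)$ is admissible. The function $V=q^\lambda/W^\lambda$ depends continuously on $\lambda$ in the supremum norm. By the proof of Lemma 6, $\mu_m(\lambda)$ is continuous.

At $\lambda=\lambda_-$, test (8) with $h=r\mathbf 1_{S_g}$. By (7),
$$\mu_m(\lambda_-)\ge\frac{\int\lambda_-w_m[g]\,r^2d\nu_g}{\int(\lambda_-\omega_g-W)\,r^2d\nu_g}>1.$$
At $\lambda=\lambda_+$, (7) and (13) give, on $S_g$,
$$|W^\lambda|-w_m[\theta^\lambda]=\lambda_+(\omega_g-w_m[g])-W-w_m[\theta_1]>0.$$
Together with (14) and Lemma 6, this gives $\mu_m(\lambda_+)<1$. Hence $\mu_m(\lambda)=1$ for some intermediate $\lambda$.

Let $h>0$ be the corresponding eigenfunction, and put
$$I=\int\omega_gh^2\,d\nu_1,\qquad J=\int Wh^2\,d\nu_g.$$
Multiply $|W^\lambda|h=\int K_mh\,d\nu_1+\lambda\int K_mh\,d\nu_g$ by $h$ and integrate against $\nu_1$. Using (14), (5), (13) and $w_m[g]\le\omega_g$, we find
$$\lambda I<\int\big(|W^\lambda|-w_m[\theta_1]\big)h^2d\nu_1\le\frac\lambda2(I+J).$$
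Thus $I<J$.

Finally, $\dot q=-q_g$ and $\dot W=-\omega_g$. So $|\dot q|\le|q^\lambda|/\lambda$, and
$$q^\lambda\dot W-\dot qW^\lambda=q_gW-q_1\omega_g.$$
The integral in (9) is therefore at least $J-I>0$. ∎

**Corollary 9 (a small central dimple).** *Let $(\theta_1,\Omega)$ be admissible, with $\theta_1$ constant near the origin. Assume $W(0)>0$ and $w_m[\theta_1]<|W|$ on $S_1$. Then there is a plateau $g$ such that, for all small $b>0$, an $m$-branch with $\Omega_\varepsilon\equiv\Omega$ issues from*
$$\theta_1-\lambda_b\,g(\cdot/b)\quad\text{for some }0<\lambda_b\le Cb^\alpha.$$
*If $\theta_1\ge0$ and $\theta_1(0)>0$, the branch is nonnegative.*

*Proof.* Take $g$ and $\lambda_\pm$ from Lemma 5 with $U\equiv W(0)$. We apply Proposition 8 to $g_b=g(\cdot/b)$ and $b^\alpha\lambda_\pm$.

For small $b$, the set $S_{g_b}\subset[0,b]$ is disjoint from $S_1$. Condition (7) holds by scaling and continuity of $W$. The first part of (13) holds because $w_m[\theta_1](0)=0<W(0)$. The second holds because, by (3), $\omega_{g_b}$ stays bounded on $S_1$, while $b^\alpha\lambda_+\to0$.

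The last claim follows from Proposition 7, since $\theta_1=\theta_1(0)>\lambda_b$ on $\operatorname{supp}g_b$. ∎

### Proof of Theorem 1(i)

Let $q_0$ be associated with $\theta_0$. Take a smooth function $0\le\chi\le1$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. Put
$$\theta_1(r)=\int_r^\infty\chi(\rho/\eta)\,q_0(\rho)\,\rho\,d\rho.$$
For small $\eta$ this is a monotone profile, constant near the origin and equal to $\theta_0$ for $r\ge\eta$. It satisfies $\|\theta_1-\theta_0\|_{C^\gamma}=O(\eta^{2-\gamma})$. Fix $\eta$ so that this norm is less than $\delta/2$.

For $\Omega\le0$, Lemma 4 gives $W\ge\omega_1>w_m[\theta_1]\ge0$ everywhere. So Corollary 9 applies. Since $\|\lambda_bg(\cdot/b)\|_{C^\gamma}=O(b^{\alpha-\gamma})$, it suffices to take $b$ small. ∎

### Proof of Theorem 1(ii)

Put $\theta_1=b^{-2}\theta_0(\cdot/b)$ and $\Omega=0$. This pair is admissible by Lemma 4. As $b\to0$, $\theta_1$ concentrates at the origin with fixed mass. Hence, locally uniformly for $r>0$,
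$$\omega_1(r)\longrightarrow U(r)=\frac{\alpha}{2\pi}\,r^{-2-\alpha}\int\theta_0\,dx. \tag{15}$$
Fix $g$ and $\lambda_\pm$ from Lemma 5 for this $U$. For small $b$, the sets $S_1$ and $S_g$ are disjoint, and (7) holds with $\omega_1$ in place of $U$.

The first part of (13) follows from Lemma 4. The second holds for small $b$, because Lemma 4 and scaling give
$$\min_{S_1}\big(\omega_1-w_m[\theta_1]\big)=c\,b^{-2-\alpha},\qquad c>0.$$
So a stationary $m$-branch issues from $\theta_1-\lambda g$ for some $\lambda\in(\lambda_-,\lambda_+)$.

The map $\Theta\mapsto b^2\Theta(b\,\cdot)$ preserves stationarity. It gives a branch issuing from $\theta_*=\theta_0-\lambda b^2g(b\,\cdot)$, and $\|\theta_*-\theta_0\|_{H^N}=O(b)$. ∎

### Proof of Theorem 2

By uniform continuity, there are $0<b_1<\dots<b_n<1$ and numbers $c_j$ with $0<|c_j|<\delta/3$ such that
$$\Big\|\theta_0-\sum_jc_j\mathbf 1_{\{r<b_j\}}\Big\|_\infty<\delta/3.$$
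Let $\theta_1=\sum_jc_jg(\cdot/b_j)$, where $g$ is an $a$-plateau. For small $a$ the layers $[(1-a)b_j,b_j]$ are disjoint, and $\|\theta_1-\theta_0\|_\infty<2\delta/3$. On the $j$-th layer,
$$W=c_jb_j^{-\alpha}\omega_g(\cdot/b_j)+O(1)\qquad(a\to0).$$
Since $\kappa_1(1)=\infty$, (6) shows that $W$ has the strict sign of $c_j$ there when $a$ is small. So $(\theta_1,\Omega)$ is admissible.

Because $\omega_g(0)>0$, a small change of $c_1$ ensures $W(0)\ne0$ and preserves these properties. By the symmetry $(\Theta,\Omega)\mapsto(-\Theta,-\Omega)$ of (2), we may assume $W(0)>0$. Lemma 4 gives $w_m[\theta_1]<|W|$ on $S_1$ for all large $m$. Now apply Corollary 9 with $b$ small. ∎

## 5. Proof of Theorem 3

For the monotone profile $\theta_0$, define
$$\Lambda_m=\inf_{0\ne h\in L^2(\nu)}\frac{\int\omega h^2d\nu-\iint K_m(r,\rho)h(r)h(\rho)\,d\nu\,d\nu}{\int h^2d\nu}.$$
By (5) and Lemma 4, $\Lambda_m\ge\min_S(\omega-w_m)>0$. We claim that it suffices to prove
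$$\Lambda_m<\omega_-. \tag{16}$$
Indeed, (16) makes $(\theta_0,\Lambda_m)$ admissible, and (8) gives $\mu_m\le1$. If $\mu_m<1$, the quotient above would always be at least $\Lambda_m+(1-\mu_m)(\omega_--\Lambda_m)$, contradicting the definition of $\Lambda_m$. So $\mu_m=1$. Now apply Proposition 7 with $\dot\theta=0$ and $\dot\Omega=1$. The integral (9) equals $-\int h^2d\nu\ne0$.

**Case (i).** By scaling, we may assume that $\theta_0$ is an $a$-plateau. The test function $h=r$ gives
$$\Lambda_m\le\frac{\iint(K_1-K_m)\,r\rho\,d\nu\,d\nu}{\int r^2d\nu}\le\max_{[1-a,1]^2}(K_1-K_m). \tag{17}$$
As $a\to0$, the right side tends to $d_m$. By (6), $\liminf\omega_-\ge d_m+\kappa_m(1)$, uniformly in the plateau. This proves (16) for small $a$.

Now let $\alpha=1$. Put
$$\xi=\frac{r^2+\rho^2}{2r\rho},\qquad Y=\xi-\cos\varphi,\qquad J_k(\xi)=\int_0^\pi Y^{-1/2}\cos k\varphi\,d\varphi.$$
Then $K_k=J_k(\xi)/(\pi\sqrt{2r\rho})$. A direct computation gives
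$$\partial_\varphi\big(Y^{-1/2}\cos\tfrac\varphi2\big)=-\tfrac12(\xi+1)\,Y^{-3/2}\sin\tfrac\varphi2.$$
Integrating by parts, we obtain for $\xi>1$
$$(\xi+1)(J_k-J_{k+1})'=-(\xi+1)\int_0^\pi\frac{\sin\big((k+\frac12)\varphi\big)\sin\frac\varphi2}{Y^{3/2}}\,d\varphi=-(k+\tfrac12)(J_k+J_{k+1})<0.$$
So $\sqrt{r\rho}\,(K_1-K_m)$ is largest at $\xi=1$, where it equals
$$d_m=\frac1\pi\sum_{k=1}^{m-1}\int_0^\pi\sin\big((k+\tfrac12)\varphi\big)\,d\varphi=\frac1\pi\sum_{k=1}^{m-1}\frac1{k+\frac12}\le\frac{\log m}\pi.$$
By (17), $\Lambda_m\le\log m/(\pi(1-a))$.

Wallis' inequality $\beta_n\ge(\pi(n+\frac12))^{-1/2}$ gives $\beta_n\beta_{n+1}\ge1/(\pi(n+1))$. By (6) and (3),
$$\omega_-\ge\frac1\pi\sum_{n\ge0}\frac{(1-a)^{2n+2}}{n+1}\ge\frac1\pi\log\frac1{2a}.$$
For $a=1/(3m)$,
$$(1-a)\log\frac1{2a}\ge\log m+\log\frac32-\frac1{2e}>\log m.$$
This proves (16).

**Case (ii).** Suppose $\omega(r_0)=\omega_-$ and $q(r_0)>0$. Then $\omega'(r_0)=0$. This follows from minimality if $r_0>0$, and from evenness if $r_0=0$.

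Let $E=[r_0+\eta,r_0+2\eta]$ with $\eta$ small. On $E$ we have $\omega\le\omega_-+C\eta^2$. Also $\nu(E)\ge c\eta(r_0+\eta)$, and (3) gives $K_m\ge c(r_0+\eta)^{-\alpha}$ on $E\times E$. Testing with $h=\mathbf 1_E$,
$$\Lambda_m\le\omega_-+C\eta^2-c\,\eta\,(r_0+\eta)^{1-\alpha}.$$
The last term has order $\eta$ if $r_0>0$, and order $\eta^{2-\alpha}$ if $r_0=0$. So (16) holds for every $m\ge2$.

**Density.** For $a$-plateaus $g$, as $a\to0$, (3) and (6) give
$$\omega_g(\tfrac12)\to2\kappa_1(\tfrac12)<\kappa_1(1)\le\liminf\omega_g(1).$$
Fix $g$ with $\omega_g(\frac12)<\omega_g(1)$. Add a small positive multiple of $e^{-1/(1-r^2)}\mathbf 1_{\{r<1\}}$. This gives a monotone profile $\tilde g$ with $S=[0,1]$, with $q>0$ on $[0,1)$, and with $\omega(\frac12)<\omega(1)$.

Let $\theta_0$ be any monotone profile. By (15), for small $b$ the profile $\tilde g+b^{-3/2}\theta_0(\cdot/b)$ has the same three properties. Its minimum $\omega_-$ is therefore attained in $[0,1)$, so it satisfies (ii). After rescaling, so does $\theta_0+b^{3/2}\tilde g(b\,\cdot)$. This profile differs from $\theta_0$ by $O(b^{1/2})$ in $H^N$. ∎

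## 6. Proof of Theorem 1(iii)

We may assume $\gamma<2$ and $\operatorname{supp}\theta_0\subset B_R$. Suppose that stationary solutions $\Theta_n$, supported in $B_R$ and not radial about any point, converge to $\theta_0$ in $C^\gamma$.

Put $\Psi_n=G\Theta_n$ and $\psi_0=G\theta_0$. The kernel of $\nabla G$ is odd and of size $|x|^{-1-\alpha}$, while $\nabla\Theta_n\to\nabla\theta_0$ in $C^{\gamma-1}$. Since $\gamma>\alpha$, it follows that $\Psi_n\to\psi_0$ in $C^2_{\rm loc}$.

**Step 1: the structure of $\Theta_n$.** We have $\nabla\psi_0=-\omega x$ with $\omega>0$. So $\Psi_n$ has a nondegenerate critical point tending to the origin. Translate it to the origin. The convergences persist, and the supports lie in $B_{R+1}$. On $B=B_{R+3}$,
$$x\cdot\nabla\Psi_n=-(\omega+o(1))|x|^2. \tag{18}$$
Evaluate (2) at $te$, divide by $t$ and let $t\to0$. Since $D^2\Psi_n(0)$ is invertible and $e$ is arbitrary, $\nabla\Theta_n(0)=0$. Hence
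$$x\cdot\nabla\Theta_n=-q|x|^2+o(1)|x|^\gamma.$$
By (2) and (18), on $B\setminus\{0\}$,
$$\nabla\Theta_n=V_n\nabla\Psi_n,\qquad V_n=V+o(1)|x|^{\gamma-2},\qquad V=q/\omega.$$
Extend $V_n$ by zero, and choose $p$ with $\frac2{2-\alpha}<p<\frac2{2-\gamma}$. Then $V_n\to V$ in $L^p(B)$, and $G:L^p(B)\to C(\overline B)$ is compact.

By (18), $\Psi_n$ decreases strictly along rays in $B$. For large $n$, each of its level sets in $B$ that meets $B_{R+2}\setminus\{0\}$ is thus a single closed curve. By (2), $\Theta_n$ is constant on that curve. So $\Theta_n=F_n(\Psi_n)$ on $B$, where $F_n$ is continuous and vanishes on $(-\infty,\psi_0(R+2)]$.

**Step 2: three solutions of a linear equation.** Let $Z$ lie in the span of $\partial_1$, $\partial_2$ and $x^\perp\cdot\nabla$, and put $z=Z\Psi_n|_{\overline B}$. Then $Z\Theta_n=V_nz$. Since $Z$ commutes with $G$,
$$z=G(V_nz). \tag{19}$$
For $\zeta\in C^1(\mathbb R)$, integration by parts gives
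$$\int_BV_nz\,\zeta(\Psi_n)\,dx=-\int_B(F_n\zeta')(\Psi_n)\,Z\Psi_n\,dx=0. \tag{20}$$
The last equality holds because the integrand is $Z$ applied to a $C^1$ function with compact support in $B$.

The map $Z\mapsto z$ is injective. Indeed, if $Z\ne0$ and $Z\Theta_n=0$, then $\Theta_n$ is zero or radial about some point. So the functions $z$ form a three-dimensional space. Choose $z^{(n)}$ in this space with supremum norm $1$ and orthogonal in $L^2(B)$ to $\partial_1\psi_0$ and $\partial_2\psi_0$.

**Step 3: the limit.** By (19) and compactness, a subsequence of $z^{(n)}$ converges uniformly to some $z\ne0$. This limit satisfies $z=G(Vz)$ and is orthogonal to $\partial_1\psi_0$ and $\partial_2\psi_0$.

By (20), $Vz$ is orthogonal to every $\zeta(\psi_0)$. Since $\psi_0$ is strictly decreasing in $r$, the angular mean of $Vz$ vanishes. Hence so does that of $z$.

Let $z_k$ be a sine or cosine coefficient of $z$ of order $k\ge1$. Then $z_k=\int K_k\,(z_k/\omega)\,d\nu$, so $z_k/\omega$ is a fixed point of $T_k$ for the admissible pair $(\theta_0,0)$.

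By Lemma 4, $T_1r=r$. This eigenfunction is positive, so Lemma 6 gives $1=\mu_1>\mu_2>\cdots$, with $\mu_1$ simple. Hence $z_k=0$ for $k\ge2$, and $z_1$ is a multiple of $r\omega$. Thus $z$ is a linear combination of $\partial_1\psi_0$ and $\partial_2\psi_0$. Orthogonality forces $z=0$, a contradiction. ∎

For comparison, the patch counterpart of Theorem 3, namely bifurcation from a disc for every $m\ge2$, is proved in [8].
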